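\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aaff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Tcal}{\mathcal T}
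\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Hbar}{\overline{\mathcal H}}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{The global residue condition in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field, we prove that a stable pointed curve is a limit of canonical divisors of given type if and only if it carries a twisted differential satisfying the global residue condition. No tameness is assumed. The smoothing can always be taken in characteristic zero and, for holomorphic types, also in the characteristic of the ground field. It follows that the conjecture of Ranganathan and Wise on Gorenstein contractions holds in every characteristic, once suitable parts of each level may be rescaled independently. Without this proviso, we show that it fails at every prime.
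\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\mu=(m_1,\ldots,m_n)$ be integers with sum $2g-2$. The stratum $\Hcal_g(\mu)\subseteq\Mcal_{g,n}$ consists of the smooth pointed curves on which $\sum m_iz_i$ is a canonical divisor. When such a curve degenerates, its differential leaves a meromorphic differential on each component of the stable limit, and the rates of vanishing arrange the components in levels. These data form a \emph{twisted differential}.

Not all twisted differentials arise as limits. Over $\CC$, Bainbridge, Chen, Gendron, Grushevsky and M\"oller proved that the only obstruction is the \emph{global residue condition} (GRC) \cite{BCGGM18}. Their theorem describes the closure of $\Hcal_g(\mu)$ in $\Mbar_{g,n}$, and it underlies the moduli space of multiscale differentials \cite{BCGGM26}.

Logarithmic geometry compactifies the strata over $\ZZ$, at the price of extra components \cite{MW,Tale}. Battistella and Bozlee single out the identification of the main component as the missing step in a characteristic-free theory \cite{BB}. To this end they state a conjecture of Ranganathan and Wise: a differential should be smoothable exactly when its tropicalisation is realisable and each of its levels descends to a generator of the dualising sheaf of a Gorenstein contraction \cite[Conjecture G]{BB}. They prove it for hyperelliptic differentials. D.~Chen and Q.~Chen prove it for one-parameter degenerations over $\CC$, taking smoothability from \cite{BCGGM18}; see \cite{CC}.

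The known smoothing theorems for general strata restrict the characteristic. Temkin and Tyomkin treat residue characteristic zero, and ask what happens in residue characteristic $p$, where their normal form for a differential on an annulus is unavailable \cite{TT}. Grushevsky, Holmes and M\"oller define the GRC in families over $\ZZ$, and prove its sufficiency when $p$ exceeds the sum of the positive $m_i$ \cite[Theorem 1.2]{GHM}. For smaller primes the strata can be non-reduced \cite[\S5]{GHM}, and residues can vanish identically on them.

We prove a smoothing theorem for all primes. Its statement requires one change in the bookkeeping. A \emph{tube} of a level graph is a connected component of the part lying at or above some level, and the \emph{floor} of a tube is the set of its lowest vertices. Thus each level is a disjoint union of floors. Two twisted differentials on the same curve are \emph{similar} if they have the same tubes and differ by one non-zero scalar on each floor. The GRC depends only on the similarity class.

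\begin{introthm}\label{thm:A}
Let $\eta$ be a twisted differential of type $\mu$ on a stable pointed curve over an algebraically closed field $k$ of any characteristic. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\eta$ satisfies the GRC;
\item $\eta$ is similar to the limit of a smoothing over a discrete valuation ring;
\item $\eta$ is similar to the limit of a smoothing whose generic fibre has characteristic zero.
\end{enumerate}
If all $m_i\geq0$, they are also equivalent to:
\begin{enumerate}[label=(\roman*),start=4]
\item $\eta$ is similar to the limit of a smoothing over $k[\![\pi]\!]$.
\end{enumerate}
\end{introthm}

The characteristic may divide any of the orders at the markings and any of the slopes at the nodes. Since similarity does not change the curve, the theorem determines the closure of every stratum.

\begin{introcor}\label{cor:B}
Let $\Hbar_g(\mu)$ be the closure of $\Hcal_g(\mu)_\QQ$ in $\Mbar_{g,n}$ over $\ZZ$. Its geometric points are exactly the stable pointed curves carrying a twisted differential of type $\mu$ which satisfies the GRC. If all $m_i\geq0$, smooth curves are dense in every fibre of $\Hbar_g(\mu)\to\Spec\ZZ$.
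\end{introcor}

Next, we return to Gorenstein curves. The notion of descent is recalled in \S\ref{sec:descent}.

\begin{introthm}\label{thm:C}
Suppose that all $m_i\geq0$. In every characteristic, a twisted differential is similar to a smoothable one if and only if each of its levels descends to a local generator of the dualising sheaf of a reduced Gorenstein contraction.
\end{introthm}

Finally, both qualifications in Theorem \ref{thm:A} are necessary.

\begin{introthm}\label{thm:D}
Let $k$ have characteristic $p>0$.
\begin{enumerate}[label=(\roman*)]
\item In genus $p+1$ there are twisted differentials of type $(p,p)$ which satisfy the GRC and descend to Gorenstein contractions, but are smoothable neither in equal nor in mixed characteristic. Conjecture G of \cite{BB}, as stated, is false in characteristic $p$.
\item For the meromorphic type $(3p-2,-p)$ in genus $p$, smooth curves are not dense in the fibre of $\Hbar_g(\mu)$ over $p$.
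\end{enumerate}
\end{introthm}

We do not determine which members of a similarity class are smoothable in small characteristic.

The proof of Theorem \ref{thm:A} is a dimension count, in the tradition of limit linear series and of \cite{FP}. It needs no transversality. In \S\ref{sec:dimension} we bound the dimension of the strata in all characteristics. In \S\ref{sec:model} we build a deformation space with one rescaling parameter for each tube, rather than one for each level. We show that the residue conditions can be imposed there without increasing the number of equations. In \S\ref{sec:smoothing} we estimate the boundary of this space. For holomorphic types it is too small to contain a component, even if all residue conditions hold identically on it. This step, Lemma \ref{lem:key}, is the reason for using tubes. Theorems \ref{thm:C} and \ref{thm:D} are proved in \S\ref{sec:conjecture}.

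\subsection*{Conventions}
The field $k$ is algebraically closed, and $2g-2+n>0$. A type $\mu$ is \emph{holomorphic} if all $m_i\geq0$, and \emph{meromorphic} otherwise. We set $\epsilon(\mu)=1$ in the first case and $\epsilon(\mu)=0$ in the second. We write $D=\sum m_iz_i$.

\section{Twisted differentials and tubes}

\subsection{Twisted differentials}
Let $(C,\bz)$ be a stable pointed curve over $k$. Let $\Gamma$ be its dual graph, with vertex set $V$ and edge set $E$, and let $C_v$ be the normalisation of the component indexed by $v$. We follow \cite[Definitions 1.1 and 1.2]{BCGGM18}.

\begin{definition}
A \emph{twisted differential} $\eta$ of type $\mu$ consists of a level function $\ell\colon V\to\mathbb R$ and non-zero rational differentials $\eta_v$ on the curves $C_v$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\eta_v$ has order $m_i$ at each $z_i\in C_v$, and no other zero or pole away from the nodes;
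\item if the ends of an edge $e$ have the same level, the two branches of the node carry simple poles with opposite residues;
\item otherwise, there is an integer $\kappa_e\geq1$ such that the order is $\kappa_e-1$ on the upper branch and $-\kappa_e-1$ on the lower one.
\end{enumerate}
\end{definition}

Edges as in (ii) are \emph{horizontal} and edges as in (iii) are \emph{vertical}. The upper and lower ends of a vertical edge are denoted by $e^+$ and $e^-$.

\subsection{Tubes}
A \emph{tube} is the vertex set of a connected component of $\Gamma_{\geq i}$, for some $i$. We borrow the word from the theory of graph associahedra \cite{CD}. Two tubes are nested or disjoint, and $V$ is a tube. Let $\Tcal$ be the set of tubes other than $V$.

The \emph{parent} $\widehat Y$ of $Y\in\Tcal$ is the smallest tube strictly containing $Y$, and $Y$ is a \emph{child} of $\widehat Y$. The \emph{floor} $Y^\flat$ is the set of vertices of minimal level in $Y$. A tube is the disjoint union of its floor and its children, so the floors partition $V$. Let $\partial Y$ be the set of edges with exactly one end in $Y$.

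\begin{lemma}\label{lem:tubes}
Let $Y\in\Tcal$. Every $e\in\partial Y$ is vertical with $e^+\in Y$, and every tube containing $e^-$ contains $\widehat Y$. For at least one $e\in\partial Y$ we have $e^-\in\widehat Y^\flat$.
\end{lemma}

\begin{proof}
The end of $e$ outside $Y$ is lower than every vertex of $Y$. A tube containing it therefore contains $Y$ strictly. Since $\widehat Y$ is connected, some $e\in\partial Y$ has $e^-\in\widehat Y$. This vertex lies in no child of $\widehat Y$, so it lies in the floor.
\end{proof}

In particular, disjoint tubes are never joined by an edge. Hence a function on $V$ which is constant on floors, and increases strictly from parent to child, has the same tubes as $\ell$.

Call a tube \emph{pole-free} if it carries no marking with $m_i<0$. The condition of \cite[Definition 1.2(4)]{BCGGM18} takes the following form.

\begin{definition}
A twisted differential satisfies the \emph{GRC} if, for every pole-free $Y\in\Tcal$,
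\begin{equation}\label{eq:GRC}
\sum_{e\in\partial Y,\ e^-\in\widehat Y^\flat}\Res_{e^-}\eta=0.
\end{equation}
Here $\Res_{e^-}\eta$ is the residue on the lower branch of the node $e$.
\end{definition}

Each of these equations involves a single floor, so the GRC is invariant under similarity.

\begin{example}\label{ex:star}
Let $\Gamma$ be a star, with $r$ leaves at level $0$ and centre at level $-1$. The tubes are $V$ and the $r$ leaves. Similarity allows the differentials on the leaves to be rescaled independently, whereas a multiscale differential remembers their ratios.
\end{example}

\subsection{Residues at nodes in families}
Residues along vanishing cycles were used in this context in \cite{TT}, and over Artinian and complete bases in \cite{NW,GHM}. We include the little that we need.

Let $A$ be a complete Noetherian local ring with residue field $k$, and let $\Ccal$ be a nodal curve over $A$ with closed fibre $C$. At each node fix a presentation $A[\![x,y]\!]/(xy-t)$ of the completed local ring. Its elements are uniquely of the form
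\[f=f_0+\sum_{j>0}f_jx^j+\sum_{j>0}f_{-j}y^j.\]
For a section $\theta=f\,dx/x=-f\,dy/y$ of $\omega_{\Ccal/A}$, define the residues along the two branches by $\Res_x\theta=f_0$ and $\Res_y\theta=-f_0$. They are $A$-linear and commute with base change. For $\kappa\geq1$ we have
\begin{equation}\label{eq:node}
x^\kappa f\,\frac{dx}{x}=-t^\kappa y^{-\kappa}f\,\frac{dy}{y},
\qquad
\Res_y\Bigl(x^\kappa f\,\frac{dx}{x}\Bigr)=-t^\kappa f_{-\kappa}.
\end{equation}
Where $t=0$, the element $-f_{-\kappa}$ is the ordinary residue of $-y^{-\kappa}f\,dy/y$ on the branch $x=0$.

\begin{lemma}\label{lem:residue}
Let $\theta$ be a section of $\omega_{\Ccal/A}$ with poles along disjoint sections $P_j$ of the smooth locus. For every vertex $v$, the residues of $\theta$ at the $P_j$ meeting $C_v$ and along the branches of nodes on $C_v$ add up to zero.
\end{lemma}

\begin{proof}
We may assume that $A$ is Artinian. Let $q\in C_v$ be a branch of a node, with coordinate $x$. Let $O\subseteq C_v$ be an affine neighbourhood of $q$ containing no other such branch, and let $B$ be the ring of functions of $\Ccal$ on $O\setminus q$. Since $t$ is nilpotent, substituting $y=t/x$ gives a map $B\to A(\!(x)\!)$.

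The induced map of flat $A$-modules $B\to A(\!(x)\!)/A[\![x]\!]$ is surjective, because it is so modulo the maximal ideal. Its kernel is therefore a flat $A$-algebra lifting $\OO(O)$. These algebras complete the open part of $\Ccal$ supported on $C_v$ to a smooth proper curve over $A$, whose completed local ring at $q$ is $A[\![x]\!]$. On this curve $\theta$ is a rational differential with residue $\Res_x\theta$ at $q$. Now apply the residue theorem for smooth proper curves over Artinian rings \cite[VII.1]{RD}.
\end{proof}

\subsection{Limits}
A \emph{smoothing} of $(C,\bz)$ of type $\mu$ consists of:
\begin{enumerate}[label=(\roman*)]
\item a complete discrete valuation ring $R$, with residue field $k$ and uniformiser $\pi$;
\item a stable pointed curve $\Ccal$ over $R$, with closed fibre $(C,\bz)$ and smooth generic fibre;
\item a differential $\phi$ on the generic fibre with divisor $D$.
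\end{enumerate}
Its \emph{limit} is defined by $\ell(v)=-\ord_{C_v}\phi$ and $\eta_v=(\pi^{\ell(v)}\phi)|_{C_v}$. A twisted differential is \emph{smoothable} if it is a limit, up to one scalar on each level and an order-preserving relabelling of the levels.

The next statement is the known half of Theorem \ref{thm:A}; compare \cite{BCGGM18,TT,GHM}.

\begin{proposition}\label{prop:limit}
The limit of a smoothing is a twisted differential satisfying the GRC.
\end{proposition}

\begin{proof}
Away from the nodes, $\pi^{\ell(v)}\phi$ generates $\omega_{\Ccal/R}(-D)$ along $C_v$. Consider a node $xy=\pi^c$, where $x$ is a coordinate on $C_v$, $y$ is a coordinate on $C_{v'}$, and $\ell(v)\geq\ell(v')$. The divisor of $\pi^{\ell(v)}\phi$ near the node is $\ell(v)-\ell(v')$ times the branch of $C_{v'}$. This branch has order $c$ in the local class group, and $c$ times it is $\divi(x)$. Hence
\[\pi^{\ell(v)}\phi=x^\kappa f\,\frac{dx}x,\qquad \kappa=\frac{\ell(v)-\ell(v')}{c}\in\ZZ,\]
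with $f$ a unit. This gives the conditions at the nodes.

By \eqref{eq:node}, for a vertical edge the element $\pi^{\ell(e^-)}\Res_{e^-}\phi$ lies in $R$ and reduces to $\Res_{e^-}\eta$. Let $Y\in\Tcal$ be pole-free. Summing Lemma \ref{lem:residue} over $v\in Y$ gives $\sum_{e\in\partial Y}\Res_{e^-}\phi=0$. Multiply by $\pi^i$, where $i$ is the level of $\widehat Y^\flat$, and reduce modulo $\pi$. By Lemma \ref{lem:tubes} the result is \eqref{eq:GRC}.
\end{proof}

\section{Dimension of the strata}\label{sec:dimension}

In characteristic zero the following bound comes from a tangent space calculation; see \cite{FP}. In small characteristic the tangent spaces can be too large, so we argue by degeneration. We use two facts, valid for $g\geq2$ in every characteristic.

\begin{enumerate}[label=(\alph*)]
\item A complete subvariety of $\Mcal_g$ has dimension at most $g-2$ \cite{Loo}.
\item Each cotangent line $\psi_i$ has positive degree on every complete irreducible curve in $\Mbar_{g,n}$ which meets $\Mcal_{g,n}$.
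\end{enumerate}

For $n=1$, statement (b) is part of \cite[Theorem 0.4]{Keel}. In general, $\psi_i$ is the pullback of the cotangent line on $\Mbar_{g,1}$, plus the boundary divisors along which $z_i$ lies on a rational tail. It remains to consider a curve contracted by the map to $\Mbar_{g,1}$. Along it, some other marking sweeps out a fixed smooth curve and collides with $z_i$, so one of these divisors is met.

\begin{proposition}\label{prop:dim}
Over any algebraically closed field, $\dim\Hcal_g(\mu)\leq2g-3+n+\epsilon(\mu)$.
\end{proposition}

\begin{proof}
We use induction on $3g-3+n$. The bound equals $\dim\Mcal_{g,n}$ if $g=0$, or if $g=1$ and $\mu$ is holomorphic. If $g=1$ and $\mu$ is meromorphic, the stratum is a proper closed subset of the irreducible stack $\Mcal_{1,n}$. So let $g\geq2$, and let $H$ be an irreducible component of dimension $\delta\geq1$. Choose a normal projective variety $B$ with a finite surjection onto the closure of $H$ in $\Mbar_{g,n}$.

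Let $\Delta\subseteq B$ be a prime divisor lying over the boundary. Apply Proposition \ref{prop:limit} to an extension of $\OO_{B,\Delta}$. We obtain a twisted differential on the geometric generic fibre over $\Delta$. Each component of that fibre lies in a smaller stratum $\Hcal_{g_v}(\mu_v)\subseteq\Mcal_{g_v,n_v}$. Let $\nu(\Delta)$ be the number of vertices for which $\mu_v$ is meromorphic. By induction,
\begin{equation}\label{eq:divisor}
\delta-1\leq\sum_v\bigl(2g_v-3+n_v+\epsilon(\mu_v)\bigr)=2g-2+n-\nu(\Delta).
\end{equation}
A vertex of minimal level has a pole at a node, so $\nu(\Delta)\geq1$.

Suppose that $\mu$ is holomorphic. If $B$ meets the boundary, it does so in a divisor, and \eqref{eq:divisor} gives the bound. Otherwise $\delta\leq g-2+n$ by (a).

Suppose that $\mu$ is meromorphic, say $m_1<0<m_2$. It suffices to find $\Delta$ with $\nu(\Delta)\geq2$. Over the locus of smooth curves, divide the leading coefficient of the differential at $z_2$ by its leading coefficient at $z_1$. The ratio is a nowhere vanishing section $c$ of
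\[\psi_2^{\otimes(m_2+1)}\otimes\psi_1^{\otimes(-m_1-1)}.\]
By (b), this line bundle has positive degree on a complete curve through a general point of $B$. Hence $c^{-1}$ does not extend to a regular section on $B$, and $c$ vanishes along some boundary divisor $\Delta$.

Let $v_1$ and $v_2$ be the vertices carrying $z_1$ and $z_2$ over $\Delta$. The valuation of $c$ is $\ell(v_1)-\ell(v_2)$, so $v_1$ is not of minimal level. Both $v_1$ and a vertex of minimal level are meromorphic. Thus $\nu(\Delta)\geq2$.
\end{proof}

We write $\Omega\Hcal_g(\mu)$ for the $\Gm$-torsor over $\Hcal_g(\mu)$ parametrising the differentials themselves.

\section{Construction of the local model}\label{sec:model}

Fix a twisted differential $\eta$ on $(C,\bz)$ satisfying the GRC, and put $\epsilon=\epsilon(\mu)$. Let $W$ be a complete discrete valuation ring of characteristic zero, with residue field $k$ and uniformiser $\varpi$.

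\subsection{The base}
Let $U$ be an affine \'etale neighbourhood of $[C,\bz]$ in $\Mbar_{g,n}\otimes W$. After shrinking it in the \'etale topology, we have the following standard description.

There are functions $t_e$ defining a smooth map $U\to\Aaff^E_W$. The nodes of the universal curve form disjoint sections over the divisors $\{t_e=0\}$. Each section has an \'etale neighbourhood which is \'etale over $\{x_ey_e=t_e\}$. Where exactly the $t_e$ with $e\in E'$ vanish, the components of the universal curve are indexed by the vertices of the graph obtained from $\Gamma$ by contracting $E\setminus E'$. For vertical $e$, we let $x_e$ be the coordinate on the upper branch.

Let $a$ be a common multiple of the $\kappa_e$. Introduce a variable $s_Y$ for each $Y\in\Tcal$, and an invertible variable $u_e$ for each vertical edge. Define a scheme $S$ over $U$ by
\begin{equation}\label{eq:chart}
t_e=u_e\prod_{Y\colon e\in\partial Y}s_Y^{a/\kappa_e}\qquad(e\text{ vertical}).
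\end{equation}
This is a variant of the toric charts of \cite{Holmes,MW,Tale}. Since $U\to\Aaff^E_W$ is smooth, $S$ is smooth over $W$, of relative dimension $3g-3+n+|\Tcal|$.

At a vertical node, let $c_e^+x_e^{\kappa_e}dx_e/x_e$ and $c_e^-y_e^{-\kappa_e}dy_e/y_e$ be the leading terms of $\eta$. Choose $o\in S(k)$ over $[C,\bz]$ at which all $s_Y$ vanish and
\begin{equation}\label{eq:match}
c_e^-=-u_e^{\kappa_e}c_e^+.
\end{equation}
Let $A$ be the completed local ring of $S$ at $o$, and let $\Ccal$ be the curve over it. The scheme $\Ccal$ is normal.

For $v\in V$ set
\[\tau_v=\prod_{Y\in\Tcal,\ v\in Y}s_Y^{-a}.\]
This depends only on the floor containing $v$. We write $\tau_Y$ for its value on $Y^\flat$. Then
\begin{equation}\label{eq:tau}
\tau_{\widehat Y}=s_Y^a\,\tau_Y,\qquad \tau_{e^+}t_e^{\kappa_e}=u_e^{\kappa_e}\tau_{e^-}.
\end{equation}

\subsection{Twisting the dualising sheaf}
Over $\{s_Y=0\}$ the nodes in $\partial Y$ persist. They cut out a subcurve $\Ccal_Y$ deforming the part of $C$ indexed by $Y$. Consider the Weil divisor $\Lambda=a\sum_{Y\in\Tcal}\Ccal_Y$ on $\Ccal$.

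Near a smooth point or a horizontal node on $C_v$ we have $\Lambda=-\divi(\tau_v)$. Near a vertical node, \eqref{eq:chart} gives
\[\divi(y_e)=\frac{a}{\kappa_e}\sum_{Y\colon e\in\partial Y}\Ccal_Y,\]
so that $\Lambda=-\divi(\tau_{e^-}y_e^{-\kappa_e})$. Hence $\Lambda$ is Cartier, and
\[\Lcal=\omega_{\Ccal/A}(\Lambda-D)\]
is a line bundle. Away from the vertical nodes it equals $\tau_v\,\omega_{\Ccal/A}(-D)$ along $C_v$. At a vertical node it is generated by
\begin{equation}\label{eq:generator}
\tau_{e^+}x_e^{\kappa_e}\frac{dx_e}{x_e}=-u_e^{\kappa_e}\tau_{e^-}y_e^{-\kappa_e}\frac{dy_e}{y_e}.
\end{equation}
By \eqref{eq:match} and the matching of horizontal residues, the sections $\tau_v\eta_v$ glue to a nowhere vanishing section of $\Lcal|_C$. We denote it again by $\eta$.

\subsection{Auxiliary poles}
Choose disjoint sections $P_1,\ldots,P_N$ of the smooth locus of $\Ccal$, away from the markings, and put $P=\sum P_j$. We take at least one on each component, and enough of them that $H^1(C,\OO_C(P))=0$. Let $v(j)$ be the vertex carrying $P_j$.

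The module $H^0(\Ccal,\Lcal(P))$ is free of rank $N-g+1$, and its formation commutes with base change. Choose a basis $\phi_0,\ldots,\phi_{N-g}$ such that $\phi_0$ lifts $\eta$. Put
\[A'=A[\![\alpha_1,\ldots,\alpha_{N-g}]\!],\qquad
\phi=\phi_0+\sum_l\alpha_l\phi_l,\qquad
\rho_j=\Res_{P_j}\bigl(\phi/\tau_{v(j)}\bigr)\in A'.\]

Modulo the maximal ideal of $A$, the $\rho_j$ are linear forms in the $\alpha_l$. They have no common non-trivial zero, because $H^0(C,\Lcal|_C)=k\eta$. Therefore
\begin{equation}\label{eq:closed}
A\longrightarrow A'/(\rho_1,\ldots,\rho_N)\quad\text{is surjective.}
\end{equation}
Over this quotient $\phi$ is a section of $\Lcal$. It vanishes nowhere, since it vanishes nowhere on the closed fibre.

\subsection{Dividing the equations}
For a vertical edge, formulae \eqref{eq:node}, \eqref{eq:tau} and \eqref{eq:generator} show that
\[r_e=\tau_{e^-}^{-1}\Res_{e^-}\phi\]
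lies in $A'$ and takes the value $\Res_{e^-}\eta$ at the closed point. For a pole-free tube $Y\in\Tcal$ define
\[F_Y=\sum_{e\in\partial Y}\frac{\tau_{e^-}}{\tau_{\widehat Y}}\,r_e.\]
These are the analogues for tubes of the functions in \cite[(3.2)]{GHM}. By Lemma \ref{lem:tubes}, each coefficient is a monomial in the variables $s$ with non-negative exponents, and it equals $1$ exactly when $e^-\in\widehat Y^\flat$. So $F_Y\in A'$, and the GRC says that $F_Y$ lies in the maximal ideal.

\begin{definition}
The \emph{local model} at $\eta$ is $Z=\Spec A'/I$, where $I$ is generated by all the $\rho_j$ and all the $F_Y$.
\end{definition}

By \eqref{eq:closed}, $Z$ is a non-empty closed subscheme of $\Spec A$. Set
\[d=2g-3+n+\epsilon+|\Tcal|.\]

\begin{proposition}\label{prop:equations}
The ideal $I$ is generated by $N-\epsilon$ elements. In particular, every irreducible component of $Z$ has dimension at least $d+1$.
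\end{proposition}

\begin{proof}
Let $Y$ be a pole-free tube. Apply Lemma \ref{lem:residue} to $\phi$, after clearing denominators, and sum over $v\in Y$. We get
\[\sum_{v(j)\in Y}\tau_{v(j)}\rho_j=
\begin{cases}\tau_{\widehat Y}F_Y&\text{if }Y\neq V,\\0&\text{if }Y=V.\end{cases}\]
The children of $Y$ are pole-free too. Subtract their identities from this one, and divide by $\tau_Y$. By \eqref{eq:tau} we obtain, in the domain $A'$,
\[\sum_{v(j)\in Y^\flat}\rho_j+\sum_{Y'\text{ child of }Y}F_{Y'}=
\begin{cases}s_Y^aF_Y&\text{if }Y\neq V,\\0&\text{if }Y=V.\end{cases}\]
The floors are disjoint and each carries some $P_j$. So for each pole-free tube we may discard one $\rho_j$ on its floor from the generators of $I$.

We have added one generator for each pole-free tube other than $V$, and removed one for each pole-free tube. The tube $V$ is pole-free exactly when $\epsilon=1$. This leaves $N-\epsilon$ generators. Finally,
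\[\dim A'-(N-\epsilon)=1+(3g-3+n+|\Tcal|)+(N-g)-(N-\epsilon)=d+1.\qedhere\]
\end{proof}

\section{Smoothing twisted differentials}\label{sec:smoothing}

\subsection{Boundary strata}
For $J\subseteq\Tcal$ and $E'\subseteq E$, let $S(J,E')\subseteq S$ be the locus where $s_Y=0$ exactly for $Y\in J$, and $t_e=0$ exactly for $e\in E'$. Assume that it is non-empty. By \eqref{eq:chart}, a vertical edge lies in $E'$ if and only if it lies in $\partial Y$ for some $Y\in J$. In particular, $E'=\emptyset$ implies $J=\emptyset$.

The fibres over $S(J,E')$ have dual graph $\Gamma'$, obtained by contracting $E\setminus E'$. We regard a vertex $w$ of $\Gamma'$ as a subset of $V$. Its normalised component $X_w$ has genus $g_w$ and $n_w$ special points. The orders of $\eta$ at the markings and at the nodes in $E'$ define a type $\mu_w$. Let $h$ be the number of vertices $w$ for which $\mu_w$ is holomorphic.

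\begin{lemma}\label{lem:key}
Suppose that $E'\neq\emptyset$. If $\mu_w$ is holomorphic, then $w$ is a tube and belongs to $J$. Consequently $h\leq|J|$.
\end{lemma}

\begin{proof}
Let $v_0$ be a lowest vertex of $w$, and let $Y$ be the tube whose floor contains $v_0$. Since $w$ is connected, $w\subseteq Y$.

Suppose that a tube $Y'\subsetneq Y$ meets $w$. It does not contain $v_0$, and $w$ is connected by edges outside $E'$. So one of these edges lies in $\partial Y'$, and $Y'\notin J$. As tubes are nested or disjoint, every tube in $J$ which meets $w$ therefore contains $Y$.

Let $e\in E'$ have an end in $w$. Since $\mu_w$ is holomorphic, $e$ is vertical and $e^+\in w$. Hence $e\in\partial Y'$ for some $Y'\in J$ meeting $w$. Then $Y'\supseteq Y$, so $e^-\notin Y$. Thus no edge joins $w$ to $Y\setminus w$, and $w=Y$ because $Y$ is connected.

Some edge of $E'$ has an end in $w$, so $Y\neq V$. By Lemma \ref{lem:tubes} we may take $e$ with $e^-\in\widehat Y$. The corresponding tube $Y'\in J$ contains $Y$ but not $\widehat Y$, so it equals $Y$.
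\end{proof}

\begin{remark}
The inequality fails if one uses a single parameter for each level. In Example \ref{ex:star}, one parameter would then separate $r$ holomorphic vertices. The difference $r-1$ has to be made up by independent residue conditions, and in characteristic $p$ these need not be independent.
\end{remark}

Let $\Sigma(J,E')$ be the scheme of finite type over $W$ parametrising a point of $S(J,E')$ together with a differential $\theta_w$ of type $\mu_w$ on each $X_w$, subject to the following condition. At each vertical $e\in E'$, the leading coefficients of the $\theta_w$ satisfy
\begin{equation}\label{eq:matchSigma}
c_e^-=-u_e^{\kappa_e}\,c_e^+\prod_{Y\notin J,\ e\in\partial Y}s_Y^a.
\end{equation}
No condition is imposed on residues.

\begin{lemma}\label{lem:Sigma}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every geometric point of $Z$ lying over $S(J,E')$ lifts to $\Sigma(J,E')$.
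\item The map $\Sigma(J,E')\to\prod_w\Omega\Hcal_{g_w}(\mu_w)\times\Gm^{\Tcal\setminus J}$, recording the $(X_w,\theta_w)$ and the non-zero $s_Y$, is quasi-finite.
\item In each geometric fibre of $S\to\Spec W$, the image of $\Sigma(J,E')$ has dimension at most
\[2g-3+n+|\Tcal|+h-|J|.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A tube in $J$ either contains $w$ or is disjoint from it. Put $\sigma_w=\prod_{Y\in J,\,w\subseteq Y}s_Y^a$. Along $X_w$, away from the vertical nodes, multiplication by $\sigma_w$ identifies $\Lcal$ with $\omega_{\Ccal/A}(-D)$. Let $\theta_w$ be the restriction of $\sigma_w\phi$ to $X_w$. Since $\phi$ generates $\Lcal$ over $Z$, formula \eqref{eq:generator} shows that $\theta_w$ has type $\mu_w$ and that
\[c_e^-/c_e^+=-u_e^{\kappa_e}\,\frac{\sigma_{w^-}\tau_{e^-}}{\sigma_{w^+}\tau_{e^+}},\]
where $w^\pm$ contains $e^\pm$. This is \eqref{eq:matchSigma}.

(ii) The pointed curves $X_w$ determine the stable curve. Hence they determine, up to finitely many choices, the point of $U$ and the identification of the components of its fibre. For vertical $e\notin E'$, the unit $u_e$ is then determined by \eqref{eq:chart}. For vertical $e\in E'$, it is determined up to finitely many choices by \eqref{eq:matchSigma}.

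(iii) By (ii) and Proposition \ref{prop:dim}, a geometric fibre of $\Sigma(J,E')$ has dimension at most
\[\sum_w\bigl(2g_w-2+n_w+\epsilon(\mu_w)\bigr)+|\Tcal|-|J|=2g-2+n+h+|\Tcal|-|J|.\]
Scaling all the $\theta_w$ simultaneously gives a free action of $\Gm$ over $S$. So the dimension of the image is smaller by at least one.
\end{proof}

\subsection{Flatness}
Let $\partial Z\subseteq Z$ be the locus of singular curves, defined by $\prod_et_e=0$. Let $Z_k\subseteq Z$ be defined by $\varpi=0$.

\begin{theorem}\label{thm:model}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The local model $Z$ is a complete intersection of dimension $d+1$, flat over $W$.
\item No irreducible component of $Z$ is contained in $\partial Z$.
\item If $\mu$ is holomorphic, no irreducible component of $Z_k$ is contained in $\partial Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound in Lemma \ref{lem:Sigma}(iii) equals $d$ when $E'=\emptyset$, since then $J=\emptyset$ and $h=\epsilon$. When $E'\neq\emptyset$ it is at most $d-\epsilon$, by Lemma \ref{lem:key}. Now $Z$ is closed in $\Spec\widehat\OO_{S,o}$, and completion preserves dimension. So Lemma \ref{lem:Sigma}(i) gives
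\[\dim Z_k\leq d,\qquad\dim(Z_k\cap\partial Z)\leq d-\epsilon.\]

By the first inequality and Proposition \ref{prop:equations}, the $N-\epsilon$ generators of $I$, followed by $\varpi$, form a regular sequence in the regular local ring $A'$. This proves (i), and shows that $Z_k$ has pure dimension $d$. If $\mu$ is holomorphic, the second inequality proves (iii). It also gives $\dim\partial Z\leq d$, which proves (ii) in this case.

It remains to prove (ii) for meromorphic $\mu$. Suppose that the generic point $\xi$ of a component of $Z$ lies over $S(J,E')$, with $E'\neq\emptyset$. By (i), $\xi$ lies over the generic point of $\Spec W$. The closure of its image in $S$ has dimension at least $d+1$ at $o$, so the generic fibre of that closure has dimension at least $d$. Lemma \ref{lem:Sigma} forces $h=|J|$. By Lemma \ref{lem:key}, the tubes in $J$ are then precisely the holomorphic vertices of $\Gamma'$.

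In particular they are pole-free and pairwise disjoint, and none contains the lower end of an edge in $E'$. For $Y\in J$ and $e\in\partial Y$, it follows that $\tau_{\widehat Y}$ and $\tau_{e^-}$ are units at $\xi$, and that $\sigma_w=1$ for the vertex $w$ containing $e^-$. Since $F_Y$ vanishes at $\xi$, the lift of $\xi$ constructed in Lemma \ref{lem:Sigma}(i) satisfies
\[\sum_{e\in\partial Y}\Res_{e^-}\theta=0\qquad(Y\in J).\]
It also has opposite residues on the two branches of each horizontal edge in $E'$.

We claim that, in characteristic zero, these conditions define a nowhere dense closed subset of $\prod_w\Omega\Hcal_{g_w}(\mu_w)$. This may be checked over $\CC$. There, periods are local coordinates on each stratum \cite[Corollary 2.3]{BCGGM19}, so the residues can be varied freely subject only to the residue theorem. Choose $w$ carrying a marked pole, and a branch $q$ of a node on $X_w$. The upper end of every vertical edge in $E'$ lies in a holomorphic vertex, so $q$ is a pole of $\theta_w$. Its residue occurs in exactly one of our conditions, while the residue at the marked pole occurs in none. Changing these two residues by opposite amounts violates that condition. This proves the claim.

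By Lemma \ref{lem:Sigma}(ii), imposing these conditions lowers the bound in Lemma \ref{lem:Sigma}(iii) from $d$ to $d-1$ on the generic fibre. This contradicts the lower bound found above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Each of (iii) and (iv) implies (ii), and (ii) implies (i) by Proposition \ref{prop:limit}.

Assume (i). By Theorem \ref{thm:model}, the element $\varpi\prod_et_e$ is not nilpotent in $A'/I$. Choose a prime ideal maximal among those not containing it. The quotient is a one-dimensional complete local domain. Its normalisation $R$ is a complete discrete valuation ring of characteristic zero with residue field $k$.

All $t_e$, and hence all $s_Y$, are non-zero in $R$. So the generic fibre over $R$ is smooth, and $\phi$ is a differential on it with divisor $D$. By construction $\phi/\tau_v$ specialises to $\eta_v$. The limit of this smoothing therefore has level function
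\[\ell'(v)=a\sum_{Y\in\Tcal,\ v\in Y}\val(s_Y),\]
and it differs from $\eta$ by one scalar on each floor. As every $\val(s_Y)$ is positive, $\ell'$ is constant on floors and increases strictly from parent to child. So it has the same tubes as $\ell$. This proves (iii).

Now let $\mu$ be holomorphic. If $C$ is singular, the same argument applied to $Z_k$ and $\prod_et_e$ proves (iv). If $C$ is smooth, take the constant family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
A curve carrying a twisted differential with the GRC lies in $\Hbar_g(\mu)$ by Theorem \ref{thm:A}(iii). Conversely, a $k$-point of $\Hbar_g(\mu)$ admits a smoothing after $k$ is extended to a larger algebraically closed field. By Proposition \ref{prop:limit}, it carries a twisted differential with the GRC over that field. Once the levels and slopes are fixed, such twisted differentials form a $k$-scheme of finite type, so one exists over $k$. The last assertion follows from Theorem \ref{thm:A}(iv).
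\end{proof}

\begin{example}
Although the criterion is independent of the characteristic, the dual graphs that satisfy it are not. Take two curves in $\Hcal_p(2p-2)$, and attach them at their marked points to $0$ and $1$ on a line marked at $\infty$. A twisted differential of type $(4p-2)$ on the resulting curve restricts to a multiple of
\[\frac{dz}{z^{2p}(z-1)^{2p}}\]
on the line. The GRC asks for its residues $\pm\binom{4p-2}{2p-1}$ to vanish. So the curve never lies in $\Hbar_{2p}(4p-2)$ in characteristic zero, and it always does in characteristic $p$.
\end{example}

\section{Gorenstein contractions and the descent conjecture}\label{sec:conjecture}

\subsection{Descent in every characteristic}\label{sec:descent}
Let $\mu$ be holomorphic, and let $i$ be a level of a twisted differential $\eta$. We modify $C$ as in \cite[\S5.1]{BB} and \cite{CC}: insert a line in each node joining $C_{>i}$ to $C_{<i}$, and sprout a line at each marking on $C_{>i}$. The new lines are placed at level $i$. Each carries the differential $y^{-\kappa}dy/y$, where $y$ vanishes at the point meeting $C_{>i}$, and $\kappa$ is $\kappa_e$ or $m_j+1$ respectively. A non-zero scalar here can be absorbed in $y$.

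We say that $\eta$ \emph{descends at level $i$} if, in the modified curve, each connected component of $C_{>i}$ can be contracted to a reduced Gorenstein singularity of the same genus, at which the differentials of level $i$ generate the dualising sheaf. This is the content of conditions (ii) and (iii) of \cite[Conjecture G]{BB} at the singular points. It can be checked one connected component at a time.

Once a smoothing is available, the contraction is obtained by the argument of \cite{CC}, which we adapt to an arbitrary discrete valuation ring.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:A}, we must show that descent at all levels is equivalent to the GRC.

Assume descent. A tube $Y\in\Tcal$ is a connected component of $\Gamma_{>i}$, where $i$ is the level of $\widehat Y^\flat$. By Rosenlicht's description of the dualising sheaf, the residues of a local section on the branches of a reduced singularity add up to zero. The new lines contribute nothing, so this is \eqref{eq:GRC}.

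Assume the GRC. Fix a level $i$ and a connected component $Y$ of $\Gamma_{>i}$. Let $(\Ccal,\phi)$ be a smoothing whose limit is similar to $\eta$. We normalise $\phi$ by a scalar, extending $R$ if necessary. If $\widehat Y^\flat$ has level $i$, we arrange that $\phi$ specialises to $\eta$ on $\widehat Y^\flat$. Otherwise, we arrange that $\phi$ has poles along $Y^\flat$ and vanishes along $\widehat Y^\flat$. In both cases $\phi$ has poles along all components in $Y$. By Lemma \ref{lem:tubes}, it vanishes along the lower end of each edge of $\partial Y$ that is to be subdivided.

Near such a node, or near a marking on $Y$, write
\[\phi=\pi^{-r}x^\kappa f\,\frac{dx}x,\]
with $r>0$ and $f$ a unit. At a node $e$ we also have $r<\kappa\val(t_e)$. After a further extension of $R$, we may assume that $\kappa$ divides $r$. Blowing up the ideal $(x,\pi^{r/\kappa})$ inserts a line with coordinate $y=\pi^{r/\kappa}/x$. On it, $\phi$ specialises to a non-zero multiple of $y^{-\kappa}dy/y$. We have thus produced the required modification near $Y$.

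Since $R$ is henselian, the components in $Y$ can be contracted to a point $q$ of a normal, proper, flat $R$-curve $\overline\Ccal$ \cite[\S6.7, Proposition 4]{BLR}. Its closed fibre has arithmetic genus $g$. It is Cohen--Macaulay and generically reduced, hence reduced. The sheaf $\omega_{\overline\Ccal/R}$ is reflexive, and $\phi$ generates it on a punctured neighbourhood of $q$. So $\phi$ generates it at $q$ as well. Restricting to the closed fibre, we find a Gorenstein singularity whose dualising sheaf is generated by the differentials of level $i$.
\end{proof}

\subsection{Counterexamples}
Let $k$ have characteristic $p>0$.

\begin{proof}[Proof of Theorem \ref{thm:D}(i)]
Put $g=p+1$, and let
\[Q=z^{p+1}+\alpha z^p+\beta z+\gamma,\qquad\gamma\neq0,\quad\gamma\neq\alpha\beta.\]
Then $Q-(z+\alpha)Q'=\gamma-\alpha\beta$. So $Q$ has $g$ distinct non-zero roots, and
\[\eta_0=\frac{z^p\,dz}{Q^2}=\frac1{\gamma-\alpha\beta}\;d\!\left(\frac{z^p(z+\alpha)}{Q}\right)\]
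is exact. It has zeroes of order $p$ at $0$ and $\infty$, and double poles without residue at the roots of $Q$.

Mark $0$ and $\infty$. At the roots, attach elliptic curves $E_1,\ldots,E_g$ with arbitrary non-zero regular differentials $\eta_1,\ldots,\eta_g$. Put the elliptic curves at level $0$ and the line at level $-1$. This twisted differential has type $(p,p)$ and satisfies the GRC. Contracting the $E_j$ gives a rational curve with $g$ cusps, and $\eta_0$ generates its dualising sheaf at each cusp.

The pointed curve and the stable differential $(\eta_1,\ldots,\eta_g)$, extended by zero on the line, define a point of the projectivised Hodge bundle over $\Mbar_{g,2}$. These points form a family of dimension
\[2+(2g-1)=2g+1.\]
Indeed, $Q$ has two moduli up to scaling $z$, and the pairs $(E_j,\eta_j)$ have $2g-1$ moduli up to a common scalar.

If the twisted differential is smoothable, its point lies in the closure of the stratum in the projectivised Hodge bundle over $\ZZ$. Each irreducible component of that closure is either flat over $\ZZ$ or contained in a fibre. By Proposition \ref{prop:dim}, all fibres of the closure therefore have dimension at most $2g$. So a general member of our family is not smoothable.

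It remains to consider the tropical condition (i) of \cite[Conjecture G]{BB}. All members of the family have the same tropicalisation, and we claim that one of them is smoothable. Let $E$ be an elliptic curve. Blow up $E\times\Spec k[\![\pi]\!]$ at a point of the closed fibre, and choose a coordinate on the exceptional line for which the node is at $1$. Take sections through $0$ and $\infty$. Cover the closed fibre by $g$ copies of $E$ and by the map $z\mapsto z^g$ on the line. This admissible cover is tame and is unramified at the nodes, so it deforms with its target \cite[\S3]{Moc}. Pulling back a non-zero regular differential from $E$ gives a smoothing of type $(p,p)$. Its limit is a member of our family, with $Q=z^g-1$.

If the conjecture held, its tropical condition would be satisfied by this member, and hence by all of them. All of them would then be smoothable, a contradiction.
\end{proof}

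\begin{remark}
The same count shows that the description of the closure of a stratum in the Hodge bundle over $\Mbar_{g,n}$ \cite[Theorem 1.3]{BCGGM18} fails in every positive characteristic. By Corollary \ref{cor:B}, the resulting description of the closure in $\Mbar_{g,n}$ remains true for all holomorphic types.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:D}(ii)]
The differential $z^{-2p}(z-1)^{-p}\,dz$ is a $p$-th power times $dz$, so its residues vanish. It has order $3p-2$ at $\infty$ and order $-p$ at $1$. Mark these two points, and attach at $0$ a hyperelliptic curve of genus $p$, at a ramification point of its double cover of the line.

The resulting curves carry twisted differentials of type $\mu=(3p-2,-p)$ satisfying the GRC. So they lie in $\Hbar_p(\mu)$, and they form a family of dimension $2p-1$. On the other hand, $\Hcal_p(\mu)_k$ has dimension at most $2p-1$ by Proposition \ref{prop:dim}. The singular curves in its closure thus form a locus of dimension at most $2p-2$, which cannot contain this family.
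\end{proof}

\end{document}
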